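\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{conj}{Duflo's conjecture}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[lem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\tP}{\widetilde{\mathcal{P}}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

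\title[Duflo's conjecture and operators on half-densities]{Duflo's conjecture and invariant differential operators on half-densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G/H$ be a homogeneous space. In 1986 Duflo asked whether the center of the algebra of invariant differential operators on half-densities on $G/H$ is isomorphic to the Poisson center of $S(\g/\h)^{\h}$. We show that the answer is negative. For an explicit pair of connected algebraic groups we compute both algebras, and find that they are commutative and not isomorphic. The example is built from the Hitchin system of a pointed curve of genus two, for which half-densities give the critical level.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\g$ be a finite dimensional complex Lie algebra, let $\h$ be a subalgebra, and denote by $\rho$ the character $\frac12\tr\ad_{\g/\h}$ of $\h$. For a character $\lambda$ of $\h$ put $\h_\lambda=\{x-\lambda(x)\mid x\in\h\}$ and
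\[
\PP_\lambda=\big(S(\g)/S(\g)\h_\lambda\big)^{\h},\qquad
\DD_\lambda=\big(U(\g)/U(\g)\h_{\lambda+\rho}\big)^{\h}.
\]
The first is a Poisson algebra and the second is an associative algebra. Suppose that $\h\subset\g$ are the Lie algebras of connected algebraic groups $H\subset G$. Then $\PP_0$ consists of the $G$-invariant functions on $T^*(G/H)$, and $\DD_0$ consists of the $G$-invariant differential operators on half-densities on $G/H$. For general $\lambda$ one twists the half-densities by $\lambda$. The following problem from \cite{D2} is usually quoted as a conjecture.

\begin{conj}
The center of $\DD_\lambda$ is isomorphic, as an algebra, to the Poisson center of $\PP_\lambda$.
\end{conj}

When $\h$ is the diagonal in $\h\oplus\h$ and $\lambda=0$, this is the Duflo isomorphism \cite{D1}. Positive results are due to Rouvi\`ere \cite{Ro} for solvable symmetric pairs, and to Knop \cite{K} for affine homogeneous spaces of reductive groups. Rybnikov \cite{Ry} studied a weak form of the conjecture for Riemannian homogeneous spaces. For nilpotent groups and commutative $\DD_\lambda$ the statement becomes the polynomial conjecture of Corwin and Greenleaf \cite{CG}, for which see \cite{BFL}. Deformation quantization was applied to the problem in \cite{CT}. The obstruction to an equivariant Poincar\'e--Birkhoff--Witt theorem for $\h\subset\g$ was found in \cite{CCT}; it concerns the whole induced module, and does not decide what happens to the invariants or to the center. To our knowledge the general conjecture has remained open. We will disprove it.

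\subsection{}\label{critical}{\scshape The critical twist.}
Let $X$ be a smooth variety, and let $D_X^{1/2}$ be the sheaf of differential operators on half-densities. It is defined whether or not the canonical bundle has a square root, and it is generated by $\OO_X$ and the Lie derivatives $L_v$ along vector fields. Writing $a\circ b=\frac12(ab+ba)$, we have
\begin{equation}\label{lie}
[L_v,g]=v(g),\qquad [L_v,L_{v'}]=L_{[v,v']},\qquad L_{gv}=g\circ L_v\qquad(g\in\OO_X).
\end{equation}
Transposition is an anti-involution $Q\mapsto Q^*$ of $D_X^{1/2}$ with $g^*=g$ and $L_v^*=-L_v$. It multiplies symbols of order $k$ by $(-1)^k$. In particular
\begin{equation}\label{odd}
\text{a nonzero operator with $Q^*=-Q$ has odd order.}
\end{equation}
Denote by $D_2^+$ the sheaf of self-adjoint operators of order at most two. Since $\frac12(Q+Q^*)$ and $Q$ have the same symbol of order two, there is an exact sequence
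\begin{equation}\label{ext}
0\rightarrow\OO_X\rightarrow D_2^+\rightarrow S^2T_X\rightarrow0 .
\end{equation}
For twisted half-densities, transposition reverses the twist. Thus $\DD_\lambda^{op}\simeq\DD_{-\lambda}$.

Our use of these facts has an analogue in the work of Fortuna \cite{Fo}, which builds on \cite{FG}. There the left and right invariant chiral differential operators on a group occur at the levels $\kappa_{crit}\pm\hbar\kappa_{kill}$, and the two centers coincide at $\hbar=0$. By taking half the difference of the two sides, Fortuna describes the quantization of the center through an explicit extension. Here half-densities take the place of the critical level, and transposition takes the place of $\hbar\mapsto-\hbar$. In our example transposition will fix every invariant operator. This forces commutativity and reduces the comparison of $\DD_0$ with $\PP_0$ to the extension (\ref{ext}), which we can compute. No result on chiral algebras will be needed.

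\subsection{}\label{pair}{\scshape Main Theorem.}
Let $E=\C^6$, with its standard basis $\epsilon_1,\dots,\epsilon_6$ and volume form. Let $P\subset SL(E)$ be the stabilizer of the flag
\[
\ell_0=\langle\epsilon_1\rangle\subset\Pi_0=\langle\epsilon_1,\epsilon_2,\epsilon_3\rangle .
\]
Put $V=S^2E\oplus S^2E$ and $W=S^2\Pi_0\oplus S^2\ell_0$. The elements of $V^*$ are pairs $(A,B)$ of symmetric bilinear forms on $E$, and $W^\perp$ is given by $A|_{\Pi_0}=0$, $B|_{\ell_0}=0$. Let $\Ga$ act on $V^*$ by
\[
(A,B)\mapsto(A,B+sA),
\]
and dually on $V$. This action preserves $W$. Let $\Gm$ act on $V$ with weight $1$. Finally let $\C^2$ be a plane on which $\Gm$ acts with weight $-3$, and $SL(E)\times\Ga$ acts trivially. Define
\[
G=(SL(E)\times\Ga\times\Gm)\ltimes(V\oplus\C^2),\qquad H=(P\times\Ga\times\Gm)\ltimes W .
\]
These groups are connected, of dimensions $81$ and $33$.

\begin{Theorem}\label{main}
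For this pair the Poisson bracket of $\PP_0$ is zero, the algebra $\DD_0$ is commutative, and $\PP_0$ is not isomorphic to $\DD_0$. Hence Duflo's conjecture is false.
\end{Theorem}

The theorem excludes all isomorphisms of algebras, compatible with filtrations or not. The pair is defined over $\mathbb{Q}$, so it also gives a counterexample among real Lie groups. Moreover the conjecture cannot be saved by changing the shift $\rho$.

\begin{cor}\label{shift}
For the same pair, there is no character $\nu$ of $\h$ such that the center of $\DD_{\lambda+\nu}$ is isomorphic to the Poisson center of $\PP_\lambda$ for every $\lambda$.
\end{cor}

We make no claim about the conjecture for special classes of spaces, such as symmetric spaces or spaces with an invariant measure.

\begin{remark}
The following picture led to the example; the proofs do not depend on it. After a Fourier transform, $G/H$ becomes a family of moduli spaces of rank two bundles on curves $C$ of genus two, with a parabolic structure at a point $c$. The invariant symbols are Hitchin Hamiltonians \cite{H}, that is, functions of a quadratic differential with a simple pole at $c$. Following Beilinson and Drinfeld \cite{BD}, one expects the invariant operators to be functions of a projective connection
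\[
\partial_z^2+\frac1{4z^2}+\frac{a}{z}+\cdots .
\]
The residue of a quadratic differential is a covector at $c$. The coefficient $a$ transforms instead as an affine connection, and $C$ carries no holomorphic affine connection. This discrepancy is the equation $\delta\hat f=y/4$ of Theorem \ref{main2}.
\end{remark}

\subsection{}{\scshape Plan of the proof.}
In Section \ref{reform} we reduce Theorem \ref{main} to the computation of two polynomial rings with a derivation. The classical ring is computed in Section \ref{classical}, assuming one geometric proposition. In Section \ref{quantum} we compute the quantum ring and its derivation, and then prove that proposition.

\section{A graded form of the Theorem}\label{reform}

\subsection{}
Consider the smaller pair
\[
G_0=SL(E)\ltimes V,\qquad H_0=P\ltimes W,
\]
and denote by $\tP$ and $\tD$ the two algebras attached to it at $\lambda=0$. The group $\Ga\times\Gm$ acts on both. The action of $\Gm$ gives a grading, which we call the \emph{weight}. The action of $\Ga$ gives a locally nilpotent derivation $\delta$ of weight zero. We normalize it by $\delta A=0$, $\delta B=A$.

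\begin{Theorem}\label{main2}
\leavevmode
\begin{enumerate}
\item $\tP$ is a polynomial ring $\C[y,\chi_0,\dots,\chi_5,f,h_0,h_1,h_2]$ with zero Poisson bracket. The generators $y,f$ have weight $3$ and the others have weight $6$. Moreover $\delta y=\delta f=0$.
\item $\tD$ is a commutative polynomial ring $\C[y,\chi_0,\dots,\chi_5,\hat f,\hat h_0,\hat h_1,\hat h_2]$, with generators of the same weights.
\item In $\tD$ we have $\delta y=0$ and $\delta\hat f=\frac14y$.
\end{enumerate}
In both rings $\Ga$ acts on $\chi(\mu)=-y^2\mu^6+\sum_{i\le5}\chi_i\mu^i$ by translating $\mu$.
\end{Theorem}

Thus the two kernels of $\delta$ differ as graded algebras. The plane $\C^2$ was put into $G$ so that the grading can be recovered from the ring structure.

\subsection{}
For a graded algebra $M=\bigoplus_{k\ge0}M_k$, give $M[u_1,u_2]$ the grading with $\deg u_i=-1$, and denote by $M^\sharp$ its part of degree zero. The next lemma is the usual reconstruction of a Cox ring. We include the proof because we do not assume finite generation.

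\begin{lem}\label{cox}
Let $M$ and $M'$ be factorial graded domains with $M_0=M'_0=\C$, each containing two coprime homogeneous elements of positive degree. If $M^\sharp\simeq M'^\sharp$ as algebras, then $M\simeq M'$ as graded algebras.
\end{lem}

\begin{proof}
The ring $R=M[u_1,u_2]$ is factorial, its units are the nonzero constants, and the prime factors of a homogeneous element are homogeneous. Let $\pi$ be a homogeneous prime. One of the two given elements of $M$ is prime to $\pi$, and so is one of $u_1,u_2$. Multiplying their powers, we see that
\begin{equation}\label{all}
\text{$R$ has homogeneous elements of every degree that are prime to $\pi$.}
\end{equation}
It follows that the fraction field $K$ of $M^\sharp$ consists of all homogeneous fractions of degree zero. It also follows that the order at $\pi$ maps $K^\times$ onto $\mathbb{Z}$, that its valuation ring is the localization of $M^\sharp$ at $\pi R\cap M^\sharp$, and that non-associate primes give different valuations. Indeed, in each case (\ref{all}) lets us adjust a degree without changing the order at a given prime.

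The ring $M^\sharp$ is the intersection of these valuation rings. It is therefore a Krull domain whose prime divisors correspond to the homogeneous primes of $R$. So its divisors are the nonzero homogeneous fractions of $R$ modulo $\C^\times$, and the degree identifies its class group with $\mathbb{Z}$. If the divisor of a fraction $g$ generates the class group, the maps $a\mapsto ag^j$ give an isomorphism
\[
\bigoplus_{j\in\mathbb{Z}}\{a\in K\mid \dv a+j\dv g\ge0\}\xrightarrow{\ \sim\ }R,
\]
which preserves or reverses degrees. Hence $M^\sharp\simeq M'^\sharp$ yields an isomorphism $M[u_1,u_2]\simeq M'[u_1,u_2]$ which preserves or reverses degrees.

The quotient of $R$ by the ideal generated by the elements of negative degree is $M$. Its quotient by the ideal generated by the elements of positive degree is $\C[u_1,u_2]$. If degrees are preserved, we get $M\simeq M'$. If they are reversed, both $M$ and $M'$ are polynomial rings on two generators of degree one.
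\end{proof}

\subsection{}
We can now deduce the results of the introduction.

\begin{proof}[Proof of (Theorem \ref{main2} $\Rightarrow$ Theorem \ref{main}).]
We have $G/H=G_0/H_0\times\C^2$, and the subgroup $\C^2$ acts by translations of the second factor. Taking invariants in stages gives
\[
\PP_0=\big(\tP[u_1,u_2]\big)^{\Ga\times\Gm},\qquad \DD_0=\big(\tD[u_1,u_2]\big)^{\Ga\times\Gm},
\]
where $u_1,u_2$ are central of weight $-3$. This proves both commutativity statements.

Let $M\subset\tP$ and $M'\subset\tD$ be the kernels of $\delta$, graded by one third of the weight. Then $\PP_0=M^\sharp$ and $\DD_0=M'^\sharp$. The kernel of a locally nilpotent derivation of a polynomial ring contains all factors of its nonzero elements, so $M$ and $M'$ are factorial. Each contains $y$ and the discriminant of the binary sextic $\chi$, and these two elements are coprime. On the other hand
\[
M_1=\C y\oplus\C f,\qquad M'_1=\C y .
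\]
By Lemma \ref{cox}, $\PP_0$ and $\DD_0$ are not isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shift}.]
Write $Z$ for the center or the Poisson center. Transposition gives $Z(\DD_\lambda)\simeq Z(\DD_{-\lambda})$, and dilation of $\g^*$ gives $Z(\PP_\lambda)\simeq Z(\PP_{2\lambda})$. If $\nu$ existed, we would obtain
\[
Z(\PP_0)\simeq Z(\DD_\nu)\simeq Z(\DD_{-\nu})\simeq Z(\PP_{-2\nu})\simeq Z(\PP_{-\nu})\simeq Z(\DD_0),
\]
contrary to Theorem \ref{main}.
\end{proof}

\section{Construction of the invariant polynomials}\label{classical}

\subsection{}\label{setup}
Identify $\mathfrak{sl}(E)$ with its dual by the trace form. The annihilator of $\p=\mathrm{Lie}\,P$ is
\[
\n=\{\xi\mid \xi\ell_0=0,\ \xi\Pi_0\subset\ell_0,\ \xi E\subset\Pi_0\}.
\]
Thus $\tP$ is the ring of $H_0$-invariant polynomials in $(\xi,A,B)\in\n\times W^\perp$. The group $P$ acts in the natural way. The group $W$ fixes $(A,B)$, and translates $\xi$ by the linear combinations of the endomorphisms
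\begin{equation}\label{theta}
w\mapsto A(x,w)\,x\quad(x\in\Pi_0),\qquad\qquad w\mapsto B(x,w)\,x\quad(x\in\ell_0).
\end{equation}

Let $\Fl=SL(E)/P$ be the variety of flags $\ell\subset\Pi$ of dimensions $1$ and $3$, and consider the vector bundle
\[
\Y=\{(\ell,\Pi,A,B)\mid A|_\Pi=0,\ B|_\ell=0\}\subset\Fl\times V^* .
\]
The cotangent space of $\Fl$ at the base flag is $\n$. Up to a factor $2$, the endomorphisms (\ref{theta}) are the differentials along $\Fl$ of the equations of $\Y$. Hence the quotient of $\n$ by their span is also the quotient of the cotangent space of $\Y$ by the differentials of the functions $v\in V$. We obtain a second description of our ring:
\begin{equation}\label{second}
\tP=\{F\in\OO(T^*\Y)^{SL(E)}\mid\{F,v\}=0\text{ for all }v\in V\}.
\end{equation}
The degree in $\xi$ corresponds to the degree along the fibers of $T^*\Y$, and we call it the \emph{order}. The weight is the degree in $(A,B)$.

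\subsection{}\label{deff}{\scshape Definition of $y$ and $f$.}
We first define some quantities which depend on a choice of basis.

\begin{defn}
A \emph{frame} at a point of $\Y$ is a basis $e_1,\dots,e_6$ of $E$ of volume one, with $\ell=\langle e_1\rangle$ and $\Pi=\langle e_1,e_2,e_3\rangle$.
\end{defn}

Given a frame, put
\[
y=\det\big(A(e_i,e_{3+j})\big)_{1\le i,j\le3}.
\]
This does not depend on the frame, and $\det A=-y^2$. The adjugate of the above matrix defines vectors $m_1,m_2,m_3\in\langle e_4,e_5,e_6\rangle$, quadratic in $A$, such that
\begin{equation}\label{dual}
A(e_i,m_j)=y\,\delta_{ij}\qquad(1\le i,j\le3).
\end{equation}
These equations determine the $m_j$ where $y\ne0$, and all identities involving the $m_j$ may be checked on that dense set. Put $b_i=B(e_1,e_i)$, and define endomorphisms $\eta_1,\eta_2$ of $E$ by
\begin{equation}\label{eta}
\eta_1e_2=m_3,\qquad\eta_1e_3=-m_2,\qquad\eta_2e_1=b_3e_2-b_2e_3,
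\end{equation}
all other values on the frame being zero.

Denote by $v_1,v_2$ the corresponding tangent vectors to $\Fl$. They depend only on $\eta_i|_\ell$ modulo $\ell$ and on $\eta_i|_\Pi$ modulo $\Pi$. Let $\omega$ be the $2$-form on $\Pi/\ell$ with $\omega(e_2,e_3)=1$. The vector $v_1$ does not move $\ell$, and
\[
A(\eta_1x,x')=y\,\omega(x,x')\qquad(x,x'\in\Pi).
\]
The vector $v_2$ does not move $\Pi$, and for $x\in\ell$ the class of $\eta_2x$ is the contraction of $e_2\wedge e_3$ with $B(x,\cdot)$. Consequently, if a change of frame multiplies $e_2\wedge e_3\in\Lambda^2(\Pi/\ell)$ by $\tau$, then
\begin{equation}\label{scale}
v_1\mapsto\tau^{-1}v_1,\qquad v_2\mapsto\tau v_2 .
\end{equation}
Furthermore $A(x,\eta_ix)=0$ for $x\in\Pi$, and $B(x,\eta_ix)=0$ for $x\in\ell$. So $v_1$ and $v_2$ are tangent to the fibers of $\Y\to V^*$. It follows that
\[
f=v_1v_2=\tr(\xi\eta_1)\tr(\xi\eta_2)
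\]
is an element of $\tP$, of order $2$ and weight $3$. The substitution $B\mapsto B+sA$ does not change $y$, $m_j$, $b_2$ or $b_3$. Hence $\delta y=\delta f=0$.

\subsection{}{\scshape Definition of $\chi_i$ and $h_j$.}
The remaining generators are obtained by shift of argument, as in \cite{Ma}; compare the quadratic tensors of \cite{BEHLV}. Attach to $(\xi,A,B)$ the skew form
\[
\Omega(w,w')=A(\xi w,w')-A(w,\xi w'),
\]
and put $\Theta=B+\mu A+\sigma\Omega$. Its determinant is even in $\sigma$, and we write
\[
\det\Theta=\sum_i\chi_i\mu^i+\sigma^2\sum_jh_j\mu^j+O(\sigma^4).
\]
Here $\chi_6=-y^2$. The $\chi_i$ have order $0$, the $h_j$ have order $2$, and all have weight $6$. The group $\Ga$ acts by translating $\mu$.

\begin{lem}
The coefficients of $\det\Theta$ belong to $\tP$.
\end{lem}

\begin{proof}
Invariance under $P$ is clear, and the translations of the first kind in (\ref{theta}) do not change $\Omega$. A translation of the second kind adds $B(x,w)A(x,w')-A(x,w)B(x,w')$ to $\Omega(w,w')$. For $x\in\ell_0$ we have $\Omega(x,\cdot)=0$ and $\Theta(x,x)=0$. The new value of $\Theta(w,w')$ is therefore
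\[
\Theta\big(w-\sigma A(x,w)x,\ w'+\sigma A(x,w')x\big).
\]
Both substitutions are unipotent, because $A(x,x)=0$.
\end{proof}

\subsection{}
Consider the map
\[
\Phi=(y,\chi_0,\dots,\chi_5,f,h_0,h_1,h_2):\n\times W^\perp\rightarrow\C^{7}\times\C^4 .
\]

\begin{lem}\label{smooth}
The map $\Phi$ is smooth at some point of $\Phi^{-1}(\{0\}\times\C^4)$.
\end{lem}

\begin{proof}
Let $\xi\epsilon_2=\epsilon_1$ and $\xi\epsilon_4=r\epsilon_2+r'\epsilon_1$, and let $\xi$ kill the other basis vectors. Choose $(A,B)\in W^\perp$ so that
\[
\Theta=\begin{pmatrix}
0&0&b&0&1&\mu\\
0&c&0&1&\mu&\sigma\\
b&0&1&t\mu&0&0\\
0&1&t\mu&a_5\mu+a_4&a_3+r\sigma&r'\sigma\\
1&\mu&0&a_3-r\sigma&a_2&a_1\\
\mu&-\sigma&0&-r'\sigma&a_1&a_0
\end{pmatrix}.
\]
On this family with eleven parameters we have $y=-t$, $m_3=-\epsilon_4$ and $f=-rb$. For $b=c=\sigma=0$ one finds
\[
\det\Theta=-t^2\mu^6+a_5\mu^5+a_4\mu^4-2a_3\mu^3+a_2\mu^2-2a_1\mu+a_0 .
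\]
For $b=t=a_0=\dots=a_5=0$ one finds
\[
\det\Theta=2\sigma^2(r'-r\mu)-c\,\sigma^2(r'-r\mu)^2 .
\]
Take the point where $r=1$ and the other parameters vanish. There $\partial_b\det\Theta=0$, since $\epsilon_3$ is orthogonal to the other basis vectors. So the derivatives of $(y,\chi_i)$ in $b,c,r,r'$ vanish. The derivatives of $(y,\chi_i)$ in $t,a_0,\dots,a_5$ form an invertible matrix, and so do the derivatives of $(f,h_0,h_1,h_2)$ in $b,c,r,r'$. Thus $d\Phi$ is onto.
\end{proof}

\subsection{}\label{fibers}
Let $(A,B)\in V^*$ be general. The planes in the quadric $\{A=0\}\subset\mathbb{P}(E)$ form two families. Accordingly the fiber of $\Y$ over $(A,B)$ is smooth with two components, each a $\mathbb{P}^1$-bundle over the threefold $N=\{A=B=0\}$.

The forms $A$ and $B$ can be diagonalized simultaneously, so some reflection preserves both. It exchanges the two components and changes the sign of $y$. Thus the components are distinguished by the value $y=\pm\sqrt{-\det A}$. Diagonalization also shows that two general pairs with the same $\chi$ are conjugate by a matrix of determinant $\pm1$. Using the reflection, we may take the determinant to be $1$.

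The proof of the following proposition is deferred to \ref{proofhitchin}.

\begin{prop}\label{hitchin}
Let $Y$ be a component of a general fiber of $\Y\to V^*$. Then $\OO(T^*Y)$ is a polynomial ring on four generators of order two.
\end{prop}

\subsection{}{\scshape Proof of Theorem \ref{main2}(1).}
By \ref{setup}, every element of $\tP$ restricts to a function on $T^*Y$. By Lemma \ref{smooth} the map $\Phi$ is dominant. By \ref{fibers} a general value of $(y,\chi_i)$ determines $Y$ up to the action of $SL(E)$. So $f,h_0,h_1,h_2$ are algebraically independent on a general $T^*Y$, and by Proposition \ref{hitchin} they generate $\OO(T^*Y)$.

Let $F\in\tP$ be homogeneous for the weight. We have just seen that, for a general value of $(y,\chi_i)$, the function $F$ is a polynomial in $f,h_0,h_1,h_2$. Hence $F=\Phi^*(F_1/F_2)$, where $F_1,F_2$ are coprime polynomials and $F_2$ involves only $y$ and the $\chi_i$. By uniqueness of this expression, $F_2$ is homogeneous.

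At the point given by Lemma \ref{smooth}, the homomorphism of local rings defined by $\Phi$ is faithfully flat. Since $F$ is regular at that point, $F_1/F_2$ is regular at its image. Therefore $F_2(0)\neq0$, and $F_2$ is constant. This shows that $\tP$ is the stated polynomial ring.

The Poisson bracket lowers the order by one, and all generators have even order. So the bracket vanishes.\qed

\section{Construction of the invariant operators}\label{quantum}

\subsection{}
The space $G_0/H_0=SL(E)\times^P(V/W)$ is the vector bundle over $\Fl$ dual to $\Y$. The Fourier transform along the fibers identifies operators on half-densities on these two bundles. Since the twist matters for us, we recall why it is preserved.

In dual local fiber coordinates $t_i$ and $s_i$, the transform is given by $\partial_{t_i}\mapsto s_i$ and $t_i\mapsto-\partial_{s_i}$. It fixes the operators on half-densities of the base. Let $v$ be a vector field on the base and let $a_{ij}$ be functions on the base. The Lie derivative along the linear vector field $v+\sum a_{ij}t_j\partial_{t_i}$ is
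\[
L_v+\sum a_{ij}\,(t_j\circ\partial_{t_i}),\qquad\text{and its transform is}\qquad L_v-\sum a_{ij}\,(s_i\circ\partial_{s_j}).
\]
The latter is the Lie derivative along the dual linear vector field. So the transform has a description on generators which does not involve the coordinates. It is therefore global, and equivariant for $SL(E)\times\Ga\times\Gm$.

The infinitesimal translation by $v\in V$ becomes multiplication by the function $v$ on $\Y$. Hence
\[
\tD=\{Q\in H^0(\Y,D_\Y^{1/2})^{SL(E)}\mid[Q,v]=0\text{ for all }v\in V\}.
\]
From now on the order of an operator means its order on $\Y$. By (\ref{second}), the principal symbol of an element of $\tD$ lies in $\tP$.

\subsection{}
To use the extension (\ref{ext}) on $\Y$ we need a vanishing statement.

\begin{lem}\label{vanish}
$H^1(\Y,\OO)=0$.
\end{lem}

\begin{proof}
Let $\Y_1\subset\mathrm{Gr}(3,E)\times V^*$ be defined by $A|_\Pi=0$. Then $\Y$ is a divisor of relative degree two in the $\mathbb{P}^2$-bundle $\mathbb{P}(\Pi)$ over $\Y_1$. The sheaf $\OO(-2)$ has no cohomology on $\mathbb{P}^2$, so $H^i(\Y,\OO)=H^i(\Y_1,\OO)$.

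The Koszul resolution of $\OO_{\Y_1}$ has terms $\Lambda^j(S^2\Pi)\otimes\OO_{V^*}$. For $j=1,\dots,6$ the Schur functors $S_\alpha\Pi$ occurring in $\Lambda^j(S^2\Pi)$ are given by
\[
(2);\quad(3,1);\quad(4,1,1),\,(3,3);\quad(4,3,1);\quad(4,4,2);\quad(4,4,4).
\]
Bott's theorem says that $S_\alpha\Pi$ is acyclic on $\mathrm{Gr}(3,E)$ if $(5,4,3,\alpha_1+2,\alpha_2+1,\alpha_3)$ has a repeated entry. Otherwise its cohomology lies in one degree, the number of transpositions of neighbors needed to make this sequence decreasing. In our list only $(4,1,1)$ has no repetition. It occurs for $j=3$ and has cohomology in degree $3$. Hence $\OO_{\Y_1}$ has no higher cohomology.
\end{proof}

\subsection{}{\scshape Proof of Theorem \ref{main2}(2).}
By Lemma \ref{vanish}, the sequence (\ref{ext}) on $\Y$ stays exact on global sections. The group $SL(E)\times\Gm$ is reductive, so $f,h_0,h_1,h_2$ have self-adjoint $SL(E)$-invariant lifts $\hat f,\hat h_0,\hat h_1,\hat h_2$ of the same weights.

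Let $Q$ be one of these lifts, and let $v\in V$. The operator $[Q,v]$ is skew-adjoint, and its symbol of order one vanishes. By (\ref{odd}) it is zero. So the four lifts lie in $\tD$, as do the functions $y$ and $\chi_i$.

The commutator of any two of these eleven self-adjoint operators is a skew-adjoint element of $\tD$. Since $\tP$ has no nonzero element of odd order, (\ref{odd}) shows that the commutator vanishes. The symbols of the eleven operators freely generate $\tP$. By induction on the order, the operators freely generate $\tD$ as a commutative algebra.\qed

\subsection{}{\scshape A formula for $\hat f$.}
Let $U^-$ be the group of block lower unitriangular matrices, with blocks of sizes $1,2,3$. Let $\Y^\circ\subset\Y$ be the part lying over the open $U^-$-orbit in $\Fl$. Over the flag $n(\ell_0,\Pi_0)$, where $n\in U^-$, we use the frame $e_i=n\epsilon_i$. The construction of \ref{deff} then gives vector fields $v_1,v_2$ on $\Y^\circ$. They fix $A$ and $B$, and they move the frame by $v_i(e_k)=\eta_ie_k$. Define
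\[
\beta=B(e_1,m_1),\qquad Q=L_{v_1}\circ L_{v_2}+\tfrac14\beta .
\]
The operator $Q$ is self-adjoint, of weight $3$ and with symbol $f$. It is invariant under $U^-$. It is also invariant under the block diagonal Levi subgroup of $P$, because that group fixes $\beta$ and multiplies $v_1,v_2$ by inverse constants.

\begin{lem}\label{local}
Let $\zeta$ be the elementary matrix $\epsilon_2\mapsto\epsilon_1$ or the elementary matrix $\epsilon_4\mapsto\epsilon_3$, and put $\gamma_s=\exp(s\zeta)$. Then $\frac{d}{ds}\gamma_s^*Q\,\big|_{s=0}$ is a function, and it vanishes on the fiber $W^\perp$ over the base flag.
\end{lem}

\begin{proof}
For our frames, the first coordinate $\Delta_1(e_1)$ and the top minor $\Delta_3(e_1,e_2,e_3)$ are equal to $1$. So (\ref{scale}) gives
\[
\gamma_s^*v_1=\tau_sv_1,\qquad\gamma_s^*v_2=\tau_s^{-1}v_2,\qquad
\tau_s=\frac{\Delta_3(\gamma_se_1,\gamma_se_2,\gamma_se_3)}{\Delta_1(\gamma_se_1)} .
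\]
Put $g=\frac{d}{ds}\tau_s|_{s=0}$. In any associative algebra
\[
(a\circ b)\circ c-a\circ(b\circ c)=\tfrac14[b,[a,c]].
\]
Together with (\ref{lie}), this shows that the derivative of $\gamma_s^*(L_{v_1}\circ L_{v_2})$ at $s=0$ is
\[
(L_{v_1}\circ g)\circ L_{v_2}-L_{v_1}\circ(g\circ L_{v_2})=-\tfrac14[v_1,v_2](g).
\]
It remains to check that $[v_1,v_2](g)$ agrees on $W^\perp$ with $\dot\beta=\frac{d}{ds}\gamma_s^*\beta|_{s=0}$. On $W^\perp$ the function $\gamma_s^*\beta$ is obtained by computing $\beta$ in the frame $\gamma_s^{-1}\epsilon_i$.

Suppose first that $\zeta\epsilon_2=\epsilon_1$. Then $-g$ is the second coordinate of $e_1$. By (\ref{eta}) we have $v_1(g)=0$ and $v_2(g)=-b_3$. Therefore
\[
[v_1,v_2](g)=-v_1\big(B(e_1,e_3)\big)=B(e_1,m_2).
\]
The change of frame replaces $e_2$ by $e_2-se_1$. By (\ref{dual}) it replaces $m_1$ by $m_1+sm_2$. So $\dot\beta=B(e_1,m_2)$, as required.

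Suppose now that $\zeta\epsilon_4=\epsilon_3$, and let $\phi$ be the fourth coordinate on $E$. Then $g=\phi(e_3)$, so $v_2(g)=0$ and $v_1(g)=-\phi(m_2)$. Differentiating (\ref{dual}) along $v_2$ gives $v_2(m_2)=-b_3m_1$. Therefore
\[
[v_1,v_2](g)=v_2\big(\phi(m_2)\big)=-b_3\,\phi(m_1).
\]
The change of frame replaces $e_4$ by $e_4-se_3$, hence $m_1$ by $m_1-s\phi(m_1)e_3$. So $\dot\beta=-b_3\,\phi(m_1)$, as required.
\end{proof}

\subsection{}{\scshape Proof of Theorem \ref{main2}(3).}
On $\Y^\circ$ the operators $\hat f$ and $Q$ are self-adjoint with the same symbol. Their difference is therefore a function, and it is $U^-$-invariant of weight $3$. The Lie algebra $\p$ is generated by its Levi subalgebra and the two matrices of Lemma \ref{local}. Hence the restriction of $\hat f-Q$ to $W^\perp$ is $P$-invariant. By part (1) it is a constant multiple of $y$. By $U^-$-invariance we get
\[
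\hat f=L_{v_1}\circ L_{v_2}+\tfrac14B(e_1,m_1)+\mathrm{const}\cdot y\qquad\text{on }\Y^\circ .
\]
The group $\Ga$ preserves the frames, the vector $m_1$, the function $y$ and the fields $v_1,v_2$. We conclude that
\[
\delta\hat f=\tfrac14A(e_1,m_1)=\tfrac14y .
\]
This proves Theorem \ref{main2}, granted Proposition \ref{hitchin}.\qed

\subsection{}\label{proofhitchin}{\scshape Proof of Proposition \ref{hitchin}.}
We will use the classical description of the intersection of two quadrics in $\mathbb{P}^5$, due to Newstead \cite{N} and to Narasimhan and Ramanan \cite{NR}. For the universal bundle see also \cite{FK}.

\begin{thm}
Let $N\subset\mathbb{P}^5$ be a smooth intersection of two quadrics, and let $C$ be the curve of genus two which parametrizes the families of planes in the quadrics containing $N$. Then $N$ is the moduli space of stable rank two bundles on $C$ with a fixed determinant $\Lambda$ of degree one. For $c\in C$, the variety of pairs consisting of a point of $N$ and a plane of the family $c$ through it is the projectivization of the universal bundle on $N\times\{c\}$.
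\end{thm}

The rest is the standard argument with spectral curves \cite{H,BNR}. We give the dimension counts, since the genus is small.

\begin{proof}[Proof of Proposition \ref{hitchin}]
By the theorem, $Y$ parametrizes stable bundles $\mathcal E$ of determinant $\Lambda$ together with a line $l\subset\mathcal E_c$. By Serre duality, a covector at such a point is a traceless map
\[
\varphi:\mathcal E\to\mathcal E\otimes K_C(c)
\]
whose residue kills $l$ and has image in $l$. The determinant of $\varphi$ defines a map
\[
\mathsf q:T^*Y\rightarrow H^0(C,K_C^2(c))\simeq\C^4,
\]
which is quadratic along the fibers. We will show that $\mathsf q^*$ is an isomorphism on functions.

\emph{The general fiber.} A general $q\in H^0(K_C^2(c))$, regarded as a section of $K_C(c)^2$, has six simple zeros, one of which is $c$. It defines a smooth double cover $\pi:C_q\to C$ of genus $6$. If $\det\varphi=q$, then the residue of $\varphi$ is nonzero and determines $l$. By \cite{BNR}, the pairs $(\mathcal E,\varphi)$ with $\det\varphi=q$ are the direct images of the line bundles $\mathcal L$ on $C_q$. The condition $\det\mathcal E=\Lambda$ reads $\mathrm{Nm}\,\mathcal L=\Lambda\otimes K_C(c)$. So $\mathcal L$ has degree $4$, and lies in a translate of the Prym variety. This variety is complete of dimension $4$, and it is connected because $\pi$ is ramified.

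Suppose that $\pi_*\mathcal L$ is not stable. Then it contains a line bundle $\mathcal M$ of degree $m\ge1$, so $\mathcal L=\pi^*\mathcal M(Z)$ for an effective divisor $Z$ of degree $4-2m\le2$. Given $Z$, the norm condition determines $\mathcal M^2$. Hence such $\mathcal L$ form a set of dimension at most $2$. The complement of this set has only constant regular functions, and it maps onto $\mathsf q^{-1}(q)$. Thus $\mathsf q$ is dominant, and every regular function on $T^*Y$ is a rational function of $\mathsf q$.

\emph{The zero fiber.} Let $\varphi\ne0$ and $\det\varphi=0$. The kernel of $\varphi$ is a line subbundle $\mathcal M$, of degree $m\le0$ by stability. The map $\varphi$ amounts to a nonzero section of $\mathcal M^2\Lambda^{-1}K_C(c)$, a line bundle of degree $2m+2$. The divisor of this section determines $\mathcal M$ up to finitely many choices, so the pair formed by $\mathcal M$ and the section depends on $2m+3$ parameters. The bundle $\mathcal E$ is a nonsplit extension, given by a point of $\mathbb{P}H^1(\mathcal M^2\Lambda^{-1})$. This projective space has dimension $1-2m$, for a total of $4$ parameters. The line $l$ is determined unless the section vanishes at $c$, and in that case one parameter is gained and one is lost.

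The zero section also has dimension $4$, so $\dim\mathsf q^{-1}(0)=4$. Dilations contract $T^*Y$ to the zero section. By semicontinuity, all fibers of $\mathsf q$ have dimension at most $4$.

\emph{Conclusion.} Write a homogeneous function on $T^*Y$ as $\mathsf q^*(F_1/F_2)$, with $F_1,F_2$ coprime homogeneous polynomials. If $F_2$ were not constant, the zero locus of $\mathsf q^*F_2$ would be nonempty of dimension $7$. It would also lie in $\mathsf q^{-1}\{F_1=F_2=0\}$, which has dimension at most $6$. Hence $F_2$ is constant.
\end{proof}

This completes the proof of Theorem \ref{main2}, and with it the proof of Theorem \ref{main}.

\end{document}
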